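\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
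\newcommand{\sF}{\mathsf{F}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title[The Orlov conjecture for $K3^{[n]}$-type]{The Orlov conjecture for hyper-K\"ahler varieties of $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that derived equivalent hyper-K\"ahler varieties of $K3^{[n]}$-type have isomorphic rational Chow motives, with no condition on their Picard groups. More generally, the Chow motive of such a variety depends only on $n$ and on the transcendental lattice. The isomorphisms respect the cup-product in cohomology, so they strengthen a theorem of Maulik--Shen--Yin on homological motives.
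\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

All varieties are complex, and hyper-K\"ahler varieties are projective. Chow groups and motives have coefficients in $\BQ$.

\subsection{The Orlov conjecture}

Two nonsingular projective varieties are \emph{derived equivalent} if their bounded derived categories of coherent sheaves are equivalent. Orlov proposed that the Chow motive cannot tell such varieties apart.

\begin{conj}[Orlov \cite{Orlov}]\label{conj}
If $X,X'$ are derived equivalent, then $h(X)\simeq h(X')$.
\end{conj}

For $K3$ surfaces this is a theorem of Huybrechts \cite{HuyM}. Fu--Vial \cite{FV} showed that the isomorphism can then be chosen to preserve the cup-product, and they conjectured the same for all hyper-K\"ahler varieties.

In higher dimension, the general results concern homological motives. Maulik--Shen--Yin \cite[Theorem 0.4]{MSY} proved the homological version of the conjecture of Fu--Vial for varieties of $K3^{[n]}$-type, and Abuaf \cite{Abuaf} extended it to all hyper-K\"ahler varieties. Both papers need conjectural input to reach Chow motives. In \cite{Abuaf} it is the nilpotence of homologically trivial correspondences. In \cite[Theorem 0.7]{MSY}, which treats moduli of sheaves on a $K3$ surface of Picard rank $1$, it is the Franchetta property for powers of $K3$ surfaces.

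\subsection{Varieties of $K3^{[n]}$-type}

We prove Conjecture \ref{conj} for all varieties of $K3^{[n]}$-type. From now on $n\geq 2$.

\begin{thm}\label{thmA}
Let $X,X'$ be derived equivalent hyper-K\"ahler varieties of $K3^{[n]}$-type. Then there is an isomorphism of Chow motives
\[
h(X)\simeq h(X')
\]
which induces an isomorphism of cohomology rings.
\end{thm}

Let $T(X)\subset H^2(X,\BZ)$ be the transcendental lattice. By Beckmann \cite[Corollary 9.3]{Beck}, derived equivalent varieties of $K3^{[n]}$-type have Hodge isometric transcendental lattices. So Theorem \ref{thmA} is a special case of the following.

\begin{thm}\label{thmB}
Let $X,X'$ be hyper-K\"ahler varieties of $K3^{[n]}$-type. Assume that $T(X)$ is Hodge isometric to $T(X')$, or more generally to a sublattice of $T(X')$ with finite cyclic quotient. Then there is an isomorphism $h(X)\simeq h(X')$ which induces an isomorphism of cohomology rings.
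\end{thm}

A smooth moduli space of stable objects on a $K3$ surface, or in the Kuznetsov component of a cubic fourfold, has the same transcendental lattice as the category; see \cite{Six}. We obtain the following, which contains \cite[Theorem 0.7(a)]{MSY} without its hypotheses.

\begin{cor}
Consider the derived category of a $K3$ surface or the Kuznetsov component of a cubic fourfold. For a primitive Mukai vector $v$ with $v^2>0$ and a generic stability condition, the Chow motive of the moduli space of stable objects depends only on $v^2$.
\end{cor}

\begin{rmk}
We do not prove that our isomorphisms preserve the cup-product modulo rational equivalence, which is what Fu--Vial predict. Nor do we treat arbitrary rational Hodge isometries, as \cite[Theorem 0.8]{MSY} does for homological motives.
\end{rmk}

\subsection{Idea of the proof}

We make no use of the kernel of the derived equivalence. Instead we show that $h(X)$ is built by a universal recipe from a motive $V$ of rank $24$, which plays the role of the Mukai lattice, and that the same $V$ works for $X'$.

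The motive $V$ is cut out by a deformation to $X\times X$ of the complex $\RHom(\CU_x,\CU_y)$ on the square of a moduli space of sheaves. It generates $h(X)$, and the problem is to compute the integrals of tautological classes, which are cycles on powers of $V$. The key is a \emph{linear} relation among these integrals. It comes from the fact that $x$ is a base point of $|K_C+x|$ on a curve $C$. This fact gives an isomorphism of complexes on a Beauville--Mukai system, and the isomorphism survives all deformations. The relation determines enough integrals to recover $h(X)$.

To compare $X$ and $X'$ we use a third variety $W$, usually of much larger dimension, with the same Mukai lattice as $X$. Brill--Noether theory exhibits the motive $V$ of $X'$ as an eigenspace of a tautological operator on $h(W)$. We compute this eigenspace with the no-ghost theorem.

Section \ref{sec1} solves the linear relation, and Section \ref{sec2} draws the consequences for motives. Section \ref{sec3} constructs the necessary complexes on Beauville--Mukai systems. In Section \ref{sec4} we deform them and prove Theorem \ref{thmB}.

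\subsection{Relations to other work}
\begin{enumerate}
\item[(a)] The formula for the diagonal that we use is due to Markman \cite{MarGen}. B\"ulles \cite{Bulles} deduced from its Chow version \cite{MZ} that the motive of a moduli space of sheaves is generated by that of the surface. Deformations of $\RHom(\CU_x,\CU_y)$ and of its convolution square were studied by Markman--Mehrotra \cite{MM}.
\item[(b)] Section \ref{sec3} is built on results of Arinkin \cite{Ar}, Addington--Donovan--Meachan \cite{ADM}, and Addington--Takahashi \cite{AT}. As in \cite{MSY}, we obtain cycles by deforming Fourier--Mukai kernels, but we use semiregularity \cite{BF,Pridham,Perry} in place of twistor lines.
\item[(c)] The idea that the cohomology of moduli of sheaves on $K3$ surfaces is governed by the physical states of a string goes back to the physics literature; see \cite{HM}. We use only the algebra of these states \cite{Bor,DDF}.
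\end{enumerate}

\section{A linear relation for tautological integrals}\label{sec1}

\subsection{The relation}

Let $V$ be an object with a nondegenerate symmetric form $\langle-,-\rangle$ in a $\BQ$-linear, idempotent complete, rigid tensor category. Let $v:\one\to V$ satisfy $\langle v,v\rangle=2-2n$. The model is the Mukai lattice with the Euler form. We write morphisms as if $V$ had elements.

Consider the graded algebras
\[
\sP=\Sym\big(v^\perp u_1\oplus Vu_2\oplus Vu_3\oplus\cdots\big),\qquad
\sF=\Sym\big(Vq_1\oplus Vq_2\oplus\cdots\big),
\]
where $u_j(x)$ and $q_j(x)$ have weight $j$. We set
\[
u_0(x)=\langle v,x\rangle,\qquad u_1(v)=0,\qquad p_m(x)=\sum_{j\geq0}m^ju_j(x).
\]
For $f\in\sF$, let $f(p)$ and $f(\bar p)$ be obtained by substituting $p_m$ and $p_{-m}$ for $q_m$ respectively. The Fock space $\sF$ carries the form with $\langle1,1\rangle=1$ for which the adjoint of $q_m(x)$ is the derivation $q_{m'}(y)\mapsto m\delta_{mm'}\langle x,y\rangle$. For $m=1$ we denote this derivation by $\partial_x$.

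\begin{defn}
A \emph{solution} is a morphism $T:\sP\to M$, vanishing in weights $>2n$, for which there is $T':\sF_{2n-2}\to M$ with
\begin{equation}\label{rel}
T\big(p_{-1}(\lambda)f(p)\big)=T'(\partial_\lambda f),\qquad \lambda\in V,\quad f\in\sF_{2n-1}.
\end{equation}
The solution is \emph{exact} if one can take $T'(f)=\frac12T(f(p))$.
\end{defn}

For fixed insertions $z_i$, the expression
\[
I(m)=T\big(p_{m_1}(z_1)p_{m_2}(z_2)\cdots\big)
\]
is a polynomial in $m$ of degree at most $2n$. It is divisible by $m_i$ if $z_i\in v^\perp$. If $z_i=v$, then setting $m_i=0$ removes this insertion, up to a nonzero scalar.

Suppose that $I$ vanishes on the hyperplane
\[
\mathbb{H}=\Big\{\sum m_i=2n-2\Big\}
\]
no matter how many insertions $v$ are added. Then $I=0$. Indeed, we can reach $\mathbb{H}$ from any $m$ by inserting $(p_{s/l}(v)/\langle v,v\rangle)^l$ with $s=2n-2-\sum m_i$. Since $u_1(v)=0$, this factor is a polynomial in $1/l$ in each weight, with constant term $1$.

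\subsection{Uniqueness}

We use repeatedly that a polynomial of degree at most $s$ on the hyperplane $\sum m_i=s$ is determined by its values at the nonnegative integer points.

\begin{lem}\label{uniq1}
Let $L:\one\to v^\perp$ satisfy $\langle L,L\rangle\neq0$. A solution which vanishes when all insertions are $v$ or $L$ is zero.
\end{lem}

\begin{proof}
Let $V'$ be the orthogonal complement of $v$ and $L$, and suppose $T\neq0$. Let $e\geq1$ be the least number of insertions from $V'$ for which $T$ is nonzero. With this $e$, let $k$ be the largest number of insertions $L$ for which $T$ is nonzero. Apply \eqref{rel} to $\lambda=L$ and $q_1(L)f$. This shows that $T'(f)=0$ if the monomial $f$ has fewer than $e$ insertions from $V'$, or has $e$ of them and $k$ insertions $L$.

Consider $I$ with $e$ insertions from $V'$, $k$ insertions $L$, and at least $2n$ insertions $v$. Let $z_1\in V'$. By \eqref{rel}, $I$ vanishes at every integer point of $\mathbb{H}$ where $m_1$ or one $v$-variable equals $-1$ and the other variables are nonnegative.

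Since $I/m_1$ has degree at most $2n-1$, it vanishes on $\mathbb{H}\cap\{m_1=-1\}$. So $I=m_1(m_1+1)I'$ on $\mathbb{H}$, with $\deg I'\leq2n-2$. For a $v$-variable $m_i$, the above points with $m_i=-1$ and $m_1\geq1$ form a simplex of size $2n-2$. Hence $I'$ is divisible by $m_i+1$. There are at least $2n$ such variables, so $I'=0$. This contradicts the choice of $e$ and $k$.
\end{proof}

\begin{lem}\label{uniq2}
Let $V=\BC v\oplus\BC x\oplus\BC y$, where $x,y\in v^\perp$ are isotropic and $\langle x,y\rangle=1$. The exact solutions $\sP\to\BC$ form a space of dimension at most $1$.
\end{lem}

\begin{proof}
We show that an exact solution $T\neq0$ has $T(u_1(x)^nu_1(y)^n)\neq0$. Choose $z_1,\dots,z_k\in\{x,y\}$, followed by at least one insertion $v$, such that $I|_{\mathbb{H}}\neq0$ and $k$ is maximal. Then $k\leq2n$. Applying \eqref{rel} to $\lambda=x$ and $q_1(y)f$ shows that $T(f(p))=0$ for all monomials $f\in\sF_{2n-2}$ with $k$ insertions from $\{x,y\}$. So $I$ vanishes at the nonnegative integer points of $\mathbb{H}$.

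For a multi-index $j$ put $(m)_j=\prod_im_i(m_i-1)\cdots(m_i-j_i+1)$. We have
\begin{equation}\label{falling}
\Big(\sum m_i-|j|\Big)(m)_j=\sum_i(m)_{j+e_i}.
\end{equation}
Thus on $\mathbb{H}$ we can write $I=\sum c_j(m)_j$ with $|j|\in\{2n-2,2n\}$. The above vanishing kills the terms with $|j|=2n-2$. Put $J(s)=\sum c_js^j$. It is homogeneous of degree $2n$, and we may assume that it is symmetric in like insertions. Fix $i$. The multinomial theorem gives
\[
\sum_m I|_{m_i=-1}\,\frac{s^m}{m!}=-\frac{\partial J}{\partial s_i}\qquad\text{on }\sum s_j=0,
\]
where $m$ runs over the nonnegative values of the other variables with sum $2n-1$. So \eqref{rel} implies that, on $\sum s_j=0$,
\begin{equation}\label{grad}
\frac{\partial J}{\partial s_i}=0\quad(i>k),\qquad
\frac{\partial J}{\partial s_i}=\sum_{j\leq k}\langle z_i,z_j\rangle s_jQ_{ij}\quad(i\leq k).
\end{equation}
Here $Q_{ij}=Q_{ji}$ does not involve $s_i$ or $s_j$.

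By the first equation, the restriction of $J$ to $\sum s_j=0$ is a polynomial $J_0(s_1,\dots,s_k)$. If $J_0=0$, then $J$ is divisible by $(\sum s_j)^2$, and $I|_{\mathbb{H}}=0$ by \eqref{falling}. So $J_0\neq0$. Substitute $s_{k+1}=-(s_1+\dots+s_k)$ and set the later variables to $0$. Then $Q_{ij}$ depends on $s_i,s_j$ only through $s_i+s_j$, and \eqref{grad} yields
\[
D^x_cJ_0=D^y_cJ_0\quad(c\geq1),\qquad\text{where}\quad D_c^z=\sum_{z_i=z}s_i\frac{\partial^c}{\partial s_i^c}.
\]
For $c=1$ this says that $J_0$ has degree $n$ in the $x$-variables and degree $n$ in the $y$-variables. For $c\geq2$ the two sides have different bidegrees, so both vanish.

Suppose that the largest exponent $c$ of an $x$-variable in $J_0$ is at least $2$. Identify the symmetrization of $\prod s_i^{j_i}$ over the $x$-variables with a monomial $\prod\xi_{j_i}$ in new variables. Then $D^x_cJ_0=c!\,\xi_1\,\partial J_0/\partial\xi_c\neq0$, a contradiction. The same applies to $y$. Hence all exponents are at most $1$, and there are exactly $n$ insertions $x$ and $n$ insertions $y$. Then $I$ is a multiple of $T(u_1(x)^nu_1(y)^n)$.
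\end{proof}

\subsection{The universal solution}

For a factorization $n-1=ab$ with $1\leq a<b$ we put
\begin{equation}\label{numbers}
d=ab+a-b,\qquad c_i=i(i+b-a+1).
\end{equation}

\begin{prop}\label{universal}
Assume $\dim V=24$. There is an exact solution $T_n:\sP\to\one$ with $T_n(1)=n+1$, given by a universal formula in $v$ and $\langle-,-\rangle$, with the following property. For $a,b$ as above, define an endomorphism $A$ of $\sF_d$ by
\[
\langle f',Af\rangle=T_n\big(f'(\bar p)f(p)\big).
\]
Then $\prod_{i=1}^a(A-c_i)=0$, and there is an isomorphism $\jmath$ from $V$ onto the $c_a$-eigenspace which multiplies the form by $\binom{a+b}{a-1}$.
\end{prop}

\begin{proof}
The statement asks for finitely many linear combinations of Brauer diagrams in $v^\perp$, with loop value $23$, satisfying finitely many identities. It suffices to construct them, equivariantly for the orthosymplectic supergroup, when $v^\perp$ is a super vector space of dimension $(23+2l\,|\,2l)$ with $l\gg0$. Indeed, the diagrams span the equivariant maps \cite{LZ}, and they are linearly independent for $l\gg0$.

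\emph{Step 1: physical states.} Let $\mathfrak h$ be the orthogonal sum of $V$ and $\BQ\bk\oplus\BQ\br$, where
\[
\langle\bk,\bk\rangle=0,\qquad\langle\bk,\br\rangle=-1,\qquad\langle\br,\br\rangle=2.
\]
Consider the vertex superalgebra of central charge $26$ with oscillators $x(i)$, $x\in\mathfrak h$, and momenta in $\BZ\bk\oplus\BZ\br\oplus\BZ v$. We choose its cocycle $\epsilon$ with $\epsilon(\bk,-)=1$. Its primary states of weight $1$, modulo the radical of the contravariant form $(-,-)$, form a Lie superalgebra $\Fg=\bigoplus\Fg_\gamma$ graded by momentum \cite[Sections 3, 5, 6]{Bor}. Directly from the definition, $\Fg_\gamma=0$ if $\langle\gamma,\gamma\rangle>2$, and $\Fg_\gamma$ is isometric to $\gamma^\perp/\gamma$ if $\gamma\neq0$ is isotropic. The no-ghost theorem \cite[Theorem 5.1]{Bor} says that $\Fg_\gamma$ has the same dimension as $\sF_i$ if $\gamma\neq0$ and $\langle\gamma,\gamma\rangle=2-2i$. (Move $\gamma$ into $\BQ\bk\oplus\BQ\br$ by an isometry. Then apply that theorem to the even part of $\sF$, and to the odd part tensored with a symplectic plane.)

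The elements $E=e^{\br}$ and $F=\pm e^{-\br}$ generate $\mathfrak{sl}_2$, and they act on $\Fg$ by mutually adjoint operators. For $x\in V$ and $m\neq0$, let $q_m(x)$ be the action of $x(-1)e^{m\bk}$. These are the operators of \cite{DDF}. The adjoint of $q_m(x)$ is $q_{-m}(x)$, and on $\Fg_\gamma$ we have
\[
[q_m(x),q_{m'}(y)]=m\,\delta_{m+m',0}\langle x,y\rangle\langle\bk,\gamma\rangle.
\]
Put $\br_\pm=\br\pm v+(1-n)\bk$, $\Omega=e^{\br_+}$, and $\Omega'=e^{-\br_-}$. For $m>0$, the elements
\begin{equation}\label{serre}
q_{-m}\Omega,\qquad q_1\Omega',\qquad E\Omega,\qquad[F,q_m],\qquad[F,[F,q_{-1}]]
\end{equation}
vanish, because their momenta have norm $>2$. So $f\mapsto f\Omega$ is an isometric embedding $\sF_i\to\Fg_{\br_++i\bk}$. It is bijective by the no-ghost theorem.

\emph{Step 2: the functional.} The states of weight $1$ and momentum $v+j\bk$ are the oscillator states of level $n$, independently of $j$. On them
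\[
q_m(x)=\operatorname{Res}_z\ x(z)\exp\Big(-m\sum_{i\neq0}\bk(i)z^{-i}/i\Big).
\]
Grade $\mathfrak h$ by giving $\bk$, $V$, $\br+\bk$ the degrees $1,0,-1$. The states of level $n$ then have degrees between $-n$ and $n$, and the coefficient of $m^j$ in $q_m(x)$ has degree $j$. The constant term is $\langle v,x\rangle$. The linear term of $q_m(v)$ is the derivation induced by
\[
\nu(y)=\langle v,y\rangle\bk-\langle\bk,y\rangle v.
\]
The isometry $R=\exp(\nu/\langle v,v\rangle)$ of $\mathfrak h$ induces isometries $\Fg_{v+j\bk}\to\Fg_{v+(j+1)\bk}$. They commute with the $q_m(x)$, since $Rx-x\in\BQ\bk$ and the above residue vanishes when $x$ is replaced by $\bk$.

Hence the operators $p_m(x)=R^{-m}q_m(x)$ on $\Fg_{\br_+-\br}$ commute and are polynomial in $m\neq0$. Their coefficients $u_j(x)$ satisfy $u_0(x)=\langle v,x\rangle$ and $u_1(v)=0$. So $\sP$ acts on $\Fg_{\br_+-\br}$, and it acts by zero in weights $>2n$. Define
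\[
T_n(\xi)=(F\Omega,\xi F\Omega),\qquad\xi\in\sP.
\]
Then $T_n(1)=\langle\br,\br_+\rangle=n+1$. The isometry $R^{2n-2}=\exp(-\nu)$ sends $\br_+$ to $\br$ and $\br$ to $\br_-$. So $R^{2n-2}F\Omega=\eta E\Omega'$ for a sign $\eta$. For $f\in\sF_{2n-1}$, the vanishing of \eqref{serre} gives
\begin{align*}
T_n(p_{-1}(\lambda)f(p))&=\eta\,(\Omega',Fq_{-1}(\lambda)Ff\Omega)
=\tfrac\eta2\,\big(\Omega',(F^2q_{-1}(\lambda)+q_{-1}(\lambda)F^2)f\Omega\big)\\
&=\tfrac\eta2\,(\Omega',F^2(\partial_\lambda f)\Omega)=\tfrac12\,T_n((\partial_\lambda f)(p)).
\end{align*}
Thus $T_n$ is an exact solution.

\emph{Step 3: the eigenspace.} We have $T_n(f'(\bar p)f(p))=(Ff'\Omega,Ff\Omega)$. So $A$ is the operator $EF$ on $\sF_d=\Fg_{\gamma_1}$, where $\gamma_i=v+(a-b)\bk+i\br$. We compute
\[
\langle\gamma_i,\gamma_i\rangle=2(i-a)(i+b),\qquad\langle\br,\gamma_i\rangle=2i+b-a.
\]
So $\bigoplus_i\Fg_{\gamma_i}$ is a finite-dimensional $\mathfrak{sl}_2$-module whose top weight space is $\Fg_{\gamma_a}=\gamma_a^\perp/\gamma_a$. This space is equivariantly isometric to $V$, by Witt cancellation in the span of $\bk,\br,v$. An irreducible summand with highest weight in $\Fg_{\gamma_i}$, $1\leq i\leq a$, contributes the eigenvalue $c_i$ to $A$. We take $\jmath=F^{a-1}/(a-1)!$.
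\end{proof}

\section{Admissible classes and Chow motives}\label{sec2}

\subsection{Ungraded morphisms}

An \emph{ungraded morphism} $M\to M'$ of Chow motives is an element of $\bigoplus_\delta\Hom(M,M'(\delta))$, and we call $\delta$ the degree. Only finitely many degrees occur. For $m\neq0$, let $\psi^m$ be multiplication by $m^\delta$ in degree $\delta$. It respects compositions and tensor products. We write $\bar f=\psi^{-1}f$.

A \emph{hermitian form} on $M$ is a nondegenerate ungraded morphism $\beta:M\otimes M\to\one$ whose transpose is $\bar\beta$. Adjoints are defined by $\beta'\circ(\bar f\otimes1)=\beta\circ(1\otimes f^\dagger)$. For a hyper-K\"ahler variety $X$ we give $h(X)$ the form $\int\alpha\alpha'\td_X$. A Fourier--Mukai kernel $\CK$ on a product $X\times Y$ of such varieties defines an ungraded morphism $[\CK]=\ch(\CK)\td_X$ from $h(X)$ to $h(Y)$. This respects compositions, and $[\CK]^\dagger=[\CK^R]$ for the right adjoint $\CK^R$.

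We also recall that two idempotents $e,e_0$ which agree modulo a nilpotent ideal are conjugate under $e_0e+(1-e_0)(1-e)$.

\subsection{Admissible classes}

\begin{defn}\label{adm}
Let $X$ be of $K3^{[n]}$-type. A class $K=\sum K_j\in\CH^*(X\times X)$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(a)] We have $K_0=2-2n$ and $K_1=0$. The component of $K$ in $H^2\otimes H^2$ is a nonzero multiple of the inverse of the Beauville--Bogomolov--Fujiki form. The ungraded endomorphism $\kappa=K\td_X$ satisfies $\kappa^\dagger=\kappa$ and $\kappa\circ\kappa=n\kappa$, and it has rank $24$ on cohomology.
\item[(b)] Viewing $K$ as a Chern character, we have $c_{2n}(-K)=[\Delta_X]$.
\item[(c)] For tuples $m=(m_1,\dots,m_k)$ of positive integers with sum $2n-2$, there are classes $D_m\in\CH^*(X^k)$, compatible with permutations, such that
\begin{equation}\label{cycle}
\int_{X_0}\td_X\prod_{i}\psi^{m_i}K_{i0}\cdot K_{0\infty}=\sum_{i:\,m_i=1}D_{m\smallsetminus m_i}\cdot K_{i\infty}
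\end{equation}
for all tuples with sum $2n-1$. Here the indices $0,1,2,\dots,\infty$ label copies of $X$. Moreover $\int_{X_0}\td_X\prod_i\psi^{m_i}K_{i0}=2D_m$ in cohomology.
\end{enumerate}
\end{defn}

For a nonsingular projective surface $\Sigma$, possibly disconnected, let $t_2(\Sigma)$ be its transcendental motive \cite{KMP}. A \emph{Mukai motive} is a motive $V=(N\otimes\one)\oplus t$ of dimension $24$ with a nondegenerate symmetric form of degree $0$, where $N$ is a $\BQ$-vector space and $t$ is a summand of some $t_2(\Sigma)(1)$. A \emph{presentation} of $K$ by $V$ is an ungraded morphism $p:V\to h(X)$ with
\[
p^\dagger p=n,\qquad pp^\dagger=\kappa.
\]
The second equation says that $K$ is the image under $\bar p\otimes p$ of the inverse form $\one\to V\otimes V$.

\begin{prop}\label{present}
Every admissible class has a presentation.
\end{prop}

\begin{proof}
Let $z$ be a complete intersection curve. By (a), the class $\zeta=K_*z$ is a nonzero multiple of an ample class plus terms of higher codimension. Take all $m_i=1$ in \eqref{cycle}, and integrate $2n-2$ of the factors against $z$. We get
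\[
\kappa\circ\zeta^{2n-2}\circ\kappa=c\,\kappa+\rho,
\]
where $c\in\BQ$ and $\rho$ factors through $\one$. Every class in $H^2(X)$ is the leading term of a class in the image of $\kappa$. So by hard Lefschetz the left-hand side has rank at least $23$ on cohomology, and $c\neq0$. The class $\zeta^{2n-2}$ is pushed forward from a surface $\Sigma$. Hence the projector $\kappa/n$ factors through $h(\Sigma)\oplus\one$.

Up to Tate twists of its summands, $h(\Sigma)\oplus\one$ is
\[
M=\one^{\oplus r}\oplus t_2(\Sigma)(1)\oplus h^1(\Sigma)^{\oplus2}.
\]
The description of $\CH^0$ and $\CH^1$ of a product shows that $M$ has no endomorphisms of negative degree. It also shows that in degree $0$ the only morphisms between different blocks are those leaving the last block. So every ungraded projector of $M$ is conjugate to a block diagonal projector of degree $0$. As $X$ has no odd cohomology, we obtain an ungraded isomorphism $p$ from a motive $V=(N\otimes\one)\oplus t$ onto the image of $\kappa$.

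Let $n\beta$ be the pullback to $V$ of the form on $h(X)$. Neither $\beta$ nor its inverse has components of negative degree. So its degree $0$ part $\beta_0$ is symmetric and nondegenerate. We have $\beta=\beta_0\circ(1\otimes\sigma)$, where $\sigma$ is self-adjoint and $\sigma-1$ has positive degrees. Give $V$ the form $\beta_0$ and replace $p$ by $p\,\sigma^{-1/2}$.
\end{proof}

\subsection{The structure of the motive}

Fix a presentation, and write $p=\sum u_j$ with $u_j\in\Hom(V,h(X)(j))$. By the description of $\CH^0$ and $\CH^1$ again, $u_j=0$ for $j<0$, and $u_0=\langle v,-\rangle$ for some $v\in N$. The conditions on $K_0$ and $K_1$ say that $\langle v,v\rangle=2-2n$ and $u_1(v)=0$. So we are in the setting of Section \ref{sec1}, with $p_m=\psi^mp$. The cup-product gives an ungraded algebra morphism $\mu:\sP\to h(X)$, of degree $i$ in weight $i$. Let
\[
T^{(\delta)}:\sP\to\one(\delta)
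\]
be the degree $\delta$ part of $\int_X\td_X\cdot\mu$. It vanishes in weights $>2n+\delta$, and it equals $\int_X\mu$ in weight $2n+\delta$.

\begin{prop}\label{integrals}
We have $T^{(\delta)}=0$ for $\delta<0$, and $T^{(0)}=T_n$.
\end{prop}

\begin{proof}
The class $\psi^mK$ is the image of the inverse form under $p_{-m}\otimes p_m$. Each $p_m$ with $m\neq0$ has a left inverse, because $p$ does. Applying these left inverses to the factors of \eqref{cycle} gives \eqref{rel}. So $T^{(\delta)}$ is a solution for every $\delta\leq0$, and the cohomological realization of $T^{(0)}$ is exact.

The classes $K_*[\mathrm{pt}]$ and $K_*z$ are algebraic and independent in cohomology, whereas $t$ carries no algebraic cohomology classes. So $\dim N\geq2$, and we can choose $L\in N$ as in Lemma \ref{uniq1}. On the insertions $v,L$, the values of $T^{(\delta)}$ lie in $\Hom(\one,\one(\delta))$. For $\delta<0$ they vanish. For $\delta=0$ they are rational numbers, computed in cohomology. They agree with the values of $T_n$ by Lemma \ref{uniq2}, applied to a complex plane containing $L$, since $T^{(0)}(1)=\chi(\CO_X)=n+1$. We conclude by Lemma \ref{uniq1}.
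\end{proof}

\begin{thm}\label{structure}
Let $X,X'$ be of $K3^{[n]}$-type, with admissible classes presented by the same Mukai motive $V$. Then there is an isomorphism $h(X)\simeq h(X')$ which induces an isomorphism of cohomology rings.
\end{thm}

\begin{proof}
After applying an isometry of $N$, we may assume that the two vectors $v$ agree. Let $M=\bigoplus_{i=0}^{2n}\sP_i(-i)$, so that $\mu:M\to h(X)$ is a morphism of degree $0$. By Definition \ref{adm}(b), $[\Delta_X]$ is the image under $\mu\otimes\mu$ of a universal element of $\bigoplus_i\sP_i\otimes\sP_{2n-i}$. Contracting this element with the transpose of $\mu$ gives a section $s:h(X)\to M$ of $\mu$. So $h(X)$ is the image of the projector $e=s\mu$.

The component $\sP_i(-i)\to\sP_j(-j)$ of $e$ is a universal linear expression in the restriction of $\int_X\mu$ to weight $2n+i-j$. By Proposition \ref{integrals}, it vanishes for $i<j$, and for $i=j$ it depends only on $(V,v)$. Hence $e$ is triangular, and it is conjugate to its diagonal part $e_0$. Since $e_0$ is the same for $X$ and $X'$, we get $h(X)\simeq(M,e_0)\simeq h(X')$.

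The cohomology of $\sP_i(-i)$ lies in degree $2i$, so $e=e_0$ in cohomology. Therefore our isomorphism commutes with the two surjective ring homomorphisms $\mu,\mu'$ from the cohomology of $\sP$. So it is a ring isomorphism.
\end{proof}

\subsection{A second copy of the Mukai motive}

Let $n-1=ab$ with $a<b$, and recall \eqref{numbers}. Define $\Sym^dK$ from the classes $\psi^mK$ by Newton's formula, and put $Z=\Sym^d(K)\td_X$.

\begin{prop}\label{second}
Let $V$ present $K$. Assume that $\prod_{i=0}^a(Z-c_i)=0$, and let $\pi$ be the projector onto the $c_a$-eigenspace of $Z$. Then there is an ungraded morphism $p':V\to h(X)$ with
\[
p'^\dagger p'=\binom{a+b}{a},\qquad p'p'^\dagger=\binom{a+b}{a}\pi.
\]
\end{prop}

\begin{proof}
Define $\vartheta:\sF_d\to h(X)$ by $f\mapsto\mu(f(p))$. Newton's formula says that $\vartheta\vartheta^\dagger=Z$. By Proposition \ref{integrals}, $\vartheta^\dagger\vartheta$ is the operator $A$ of Proposition \ref{universal} plus terms of positive degree. The self-adjoint projector $e=\vartheta^\dagger\pi\vartheta/c_a$ is a polynomial in $\vartheta^\dagger\vartheta$. So it has nonnegative degrees, and its degree $0$ part is $\jmath\jmath^\dagger/r$, where $r=\binom{a+b}{a-1}$.

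The endomorphism $\sigma=\jmath^\dagger e\jmath/r$ is self-adjoint, and $\sigma-1$ has positive degrees. Put $\jmath'=e\jmath\,\sigma^{-1/2}$. Then $\jmath'^\dagger\jmath'=r$. The projector $e-\jmath'\jmath'^\dagger/r$ has positive degrees, so it is zero. Since $c_ar=a^2\binom{a+b}{a}$, we can take $p'=\vartheta\jmath'/a$.
\end{proof}

\section{Complexes on Beauville--Mukai systems}\label{sec3}

\subsection{Frames}\label{frames}

For $X$ of $K3^{[n]}$-type, the Looijenga--Lunts--Verbitsky (LLV) algebra $\so(U\oplus H^2(X))$ acts on $H^*(X,\BQ)$, where $U$ is the hyperbolic plane. Its subalgebra $\so(H^2(X))$ acts by derivations. We write $\widetilde H(S)$ for the Mukai lattice of a $K3$ surface $S$, and $P^H$ for the action of a Fourier--Mukai functor $P$ on cohomology. Isomorphisms of functors are always meant on the level of kernels.

\begin{defn}
A \emph{frame} consists of a Fourier--Mukai functor $P:D^b(S)\to D^b(X)$, a class $B\in\Pic(X)_\BQ$, and an isometric embedding $\iota:H^2(X,\BQ)\to\widetilde H(S,\BQ)$ such that
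\begin{enumerate}
\item[(a)] $P^RP\simeq\id\otimes H_P$, where $H_P$ is a vector space in nonnegative even degrees with $\dim H^0_P=\dim H^2_P=1$, and
\item[(b)] $e^BP^H$ is equivariant for $\so(H^2(X))$, which acts on $\widetilde H(S,\BQ)$ through $\iota$.
\end{enumerate}
\end{defn}

Let $(S,H)$ be a polarized $K3$ surface of genus $g\geq2$. Below we quote finitely many statements from \cite{ADM,AT,MarBN} about surfaces of Picard rank $1$. By spreading out from the geometric generic fiber, they hold on a dense Zariski open subset of the moduli space. We shrink this subset so that all curves in $|H|$ are integral. We call $(S,H)$ \emph{good} if it lies in this subset and some divisor on $S$ has degree $1$ on $H$. All moduli spaces of sheaves with $c_1=H$ used below are then fine, so no Brauer classes appear. In this section $(S,H)$ is good and has Picard rank $20$.

Let $\CC\to\BP=|H|$ be the universal curve, and let $W\to\BP$ be the moduli space of sheaves with Mukai vector $w=(0,H,0)$. Let $\CU$ be a universal sheaf on $S\times W$, and let $P:D^b(S)\to D^b(W)$ be the associated functor. For a point $y\in W$ put
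\[
\CN=\det\RHom(\CU_y,\CU)\in\Pic(W),\qquad B=\frac{c_1(\CN)}{2g-2}.
\]
Mukai's isometry $\iota$ identifies $H^2(W,\BZ)$ with $w^\perp$.

The triple $(P,B,\iota)$ is a frame. Condition (a) holds with $H_P=H^*(\BP^{g-1})$ by \cite{ADM}. Condition (b) is Markman's invariance of the normalized Chern character of $\CU$ \cite{MarMon}. We need one more fact from \cite{MarMon}. Let $\Gamma$ be the group generated by the Eichler transvections of $w^\perp$. Then $\Gamma$ acts on $H^*(W,\BQ)$, through the exponential of the LLV action, by monodromy operators.

We write $\CF=PP^R[-2]$. This is the complex on $W\times W$ with fibers $\RHom(\CU_x,\CU_y)$.

\subsection{The base point relation}

Let $\Psi_d:D^b_{\FS_d}(S^d)\to D^b(S^{[d]})$ be the functor which pulls back to the isospectral Hilbert scheme, pushes forward, and takes anti-invariants. It is an equivalence \cite{Haiman,Krug}. For $\CA\in D^b_{\FS_{d-1}}(S^{d-1})$, consider the induced $\FS_d$-equivariant object $\Ind(\CA\boxtimes\CO_\Delta)$ on $S^d\times S$. Then
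\begin{equation}\label{nested}
\Psi_d\big(\Ind(\CA\boxtimes\CO_\Delta)\big)\simeq R\beta_*L\alpha^*\Psi_{d-1}(\CA),
\end{equation}
where $\alpha$ and $\beta$ map the nested Hilbert scheme $S^{[d-1,d]}$ to $S^{[d-1]}$ and $S^{[d]}\times S$. This follows from flat base change, since by \cite[Section 3]{Haiman} the structure sheaf of the nested isospectral Hilbert scheme pushes forward to that of the isospectral Hilbert scheme.

Put $\CQ_d=\Psi_d(\CU^{\boxtimes d})$. We recall the results of Arinkin \cite[Theorems A, C and Section 4]{Ar}, which hold in families; see also \cite{ADM}. Let $\overline J\to\BP$ be a compactified Jacobian of any degree. On $\overline J\times_\BP W$, the formula
\[
\det R\Gamma(\CU)\otimes\det R\Gamma(\CU\otimes I)^{-1},\qquad I\in\overline J,
\]
defines a line bundle where one of the two sheaves is locally free. It extends to a maximal Cohen--Macaulay sheaf $\overline\CP$, flat over both factors. This sheaf is the kernel of an equivalence whose inverse has kernel $\overline\CP^\vee[g]$, up to a line bundle on $\BP$. The object $\CQ_d$ is the maximal Cohen--Macaulay sheaf on $\CC^{[d]}\times_\BP W$ which extends $\det R\Gamma(\CU|_Z)$. Up to a line bundle on $\CC^{[d]}$, it is the pullback of $\overline\CP$ under the Abel--Jacobi map $Z\mapsto I_{Z/C}$.

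\begin{prop}\label{basepoint}
There is an equivariant coherent sheaf $\CA$ on $S^{2g-2}$ such that, pushing forward along $W$,
\begin{enumerate}
\item[(a)] $R\pr_*(\CU^{\boxtimes(2g-1)}\boxtimes\CU^\vee\otimes\CN)\simeq\Ind(\CA\boxtimes\CO_\Delta)[-g-1]$ equivariantly, and
\item[(b)] $R\pr_*(\CU^{\boxtimes(2g-2)}\otimes\CN)=2\,\CA[-g-1]$ in equivariant $K$-theory.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gr$ be the Grassmannian of pencils $\Pi\subset H^0(S,H)$. The base scheme $Z_\Pi$ defines a morphism $\Gr\to S^{[2g-2]}$. Let $\Fl\to\Gr$ be the $\BP^1$-bundle of flags $\BC s\subset\Pi$, and let $\ell=\Pi/\BC s$. The relative canonical bundle is $\omega=\CO_\BP(-1)\otimes\ell^{-1}$.

On the curve $C=\{s=0\}$ we have $I_{Z_\Pi/C}=\CO_C(-H)\otimes\ell$. The class $\CO_S-\CO_S(-H)+\CU_y^\vee$ has Mukai vector $(0,0,1-g)$, and $\det(\CU|_{\mathrm{pt}\times W})=\CO_\BP(1)$. Hence
\[
M:=\det R\Gamma(\CU|_{Z_\Pi})\otimes\CN\otimes\omega_\BP\simeq\CO_\BP(1-g)\otimes\ell^{2g-2}\otimes\omega_\BP.
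\]
This line bundle comes from $\Fl$ and has degree $-2$ on the fibers over $\Gr$. So $M=\omega\otimes M_0$ with $M_0\in\Pic(\Gr)$. Let $\CA$ be the preimage under $\Psi_{2g-2}$ of the pushforward of $M_0$. The map from $\Gr$ to the symmetric product is nonconstant, hence finite. The isospectral Hilbert scheme is finite and flat over $S^{[2g-2]}$. It follows that $\CA$ is a sheaf.

(a) Apply $\Psi_{2g-1}$ to the left-hand side. Let $\overline J$ have degree $-1$. Up to line bundles on $\CC^{[2g-1]}$ and $\CC$, the sheaves $\CQ_{2g-1}\otimes\CN$ and $\CU=\CQ_1$ are the pullbacks of $\overline\CP$ under
\[
Z\mapsto I_{Z/C}(H),\qquad x\mapsto I_{x/C}.
\]
The first map is a $\BP^{g-1}$-bundle \cite{AK}. By Arinkin's theorem, we therefore obtain a line bundle on the nonsingular variety $Y=\CC^{[2g-1]}\times_{\overline J}\CC$, placed in degree $g+1$.

The fiber of $Y$ over $(C,x)$ is $\BP\Hom(I_{x/C},\omega_C)$. It equals $\BP H^0(\omega_C)$, as both have dimension $g-1$. So $Y$ parametrizes a flag $\BC s\subset\Pi$ and a point $x\in C$, and
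\[
Z_\Pi\subset Z,\qquad I_{Z_\Pi}/I_Z=\ell\otimes\CO(-H)|_x.
\]
In other words $Y=\BP(I_{Z_\Pi})$ is the fiber product of $\Gr$ and $S^{[2g-2,2g-1]}$ over $S^{[2g-2]}$. It has the expected dimension, so this product is Tor-independent.

It suffices to identify the line bundle where $x$ is a smooth point of $C$, as the complement has codimension $2$. There
\[
\CQ_{2g-1}=\det R\Gamma(\CU|_{Z_\Pi})\otimes\CU|_x\otimes\ell\otimes\CO(-H)|_x,\qquad
\CU^\vee[1]=\CU|_x^{-1}\otimes\CO(H)|_x\otimes\CO_\BP(1).
\]
The top direct image commutes with base change, and that of $\CO_W$ on $\BP$ is $\omega_\BP$. So the line bundle is $M\otimes\ell\otimes\CO_\BP(1)=M_0$. Now (a) follows from \eqref{nested}.

(b) Let $\overline J$ have degree $0$. By the same theorem, the image of the left-hand side under $\Psi_{2g-2}$ is, up to a line bundle, the derived pullback to $\CC^{[2g-2]}$ of the zero section of $\overline J$, shifted by $-g$. The preimage of the zero section is $\Fl$, and the top cohomology sheaf is $M$. The conormal space of the zero section is $H^0(\omega_C)=\Hom(\BC s,H^0(S,H)/\BC s)$. The excess conormal space is the line of forms vanishing on $Z_\Pi$, which is $\omega^{-1}$. So the class is $(-1)^g(M-M\otimes\omega^{-1})$. It pushes forward to $(-1)^{g+1}2M_0$ on $\Gr$.
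\end{proof}

\subsection{The Brill--Noether functor}

Let $g-1=ab$ with $1\leq a<b$, and recall \eqref{numbers}. Let $M_j$ be the moduli space of sheaves with Mukai vector $(j,H,j+b-a)$, with universal sheaf $\CE_j$. Then $M_0$ is a compactified Jacobian, $M_1=S^{[d]}$, the space $S':=M_a$ is a $K3$ surface, and $M_j$ is empty for $j>a$.

The exact sequences $0\to\CO_S^i\to E\to E'\to0$ define correspondences between $M_j$ and $M_{j-i}$. By \cite{AT}, suitable line bundles on them are the kernels $F^{(i)}:D^b(M_j)\to D^b(M_{j-i})$ of a categorical $\mathfrak{sl}_2$-action in the sense of \cite{CKL}. We write $F=F^{(1)}$. In particular, $F^i$ is a sum of $i!$ shifts of $F^{(i)}$, all of the same parity. For $j\geq1$ we have, up to even shifts of the summands,
\begin{equation}\label{sl2}
F^RF\simeq FF^R\oplus\id^{\oplus(2j+b-a)}\quad\text{on }M_j.
\end{equation}
On $M_a$, the relations give $F^{(a)R}F^{(a)}\simeq\id\otimes H^*(\Gr(a,a+b))$.

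The correspondence between $M_1$ and $M_0$ is $\CC^{[d]}$. By the Brill--Noether stratification \cite{MarBN}, outside a subset of codimension at least $2$ it is a projective bundle over an open subset of $S^{[d]}$, with relative hyperplane class $\CO_\BP(1)$. So every line bundle on it comes from $M_1\times M_0$. Hence there is an equivalence $\Phi:D^b(M_0)\to D^b(W)$ such that $\Phi F$ has kernel $\CQ_d$, up to a line bundle on $S^{[d]}$. We put
\[
G_i=\Phi F^{(i)}:D^b(M_i)\to D^b(W),\qquad Z_i=G_iG_i^R,\qquad G=G_a.
\]

\begin{lem}\label{Z}
We have $Z_1\simeq\Sym^d(\CF)[2d]$ and $\Ext^{\mathrm{odd}}(Z_i,Z_j)=0$. The convolution $Z_1Z_i$ is a sum of $(i+1)^2$ even shifts of $Z_{i+1}$ and $c_i$ even shifts of $Z_i$, where $Z_{a+1}=0$.
\end{lem}

\begin{proof}
The first claim holds because $\Psi_d$ is an equivalence. Left and right adjoints differ by even shifts. So for $m\geq1$ the group $\Ext^*(\id_{M_j},(FF^R)^m)$ is an even shift of $\Ext^*(\id_{M_{j+1}},(F^RF)^m)$. The $M_j$ have no odd Hochschild cohomology. By \eqref{sl2} and descending induction on $j$, all these groups lie in even degrees. Thus there are no odd extensions between powers of $Z_1$. By \eqref{sl2} again, an even shift of $Z_i$ is a summand of $Z_1^i$, which gives the second claim. The decomposition of $Z_1Z_i$ is the usual $\mathfrak{sl}_2$-relation. Its shifts are even, since otherwise there would be odd extensions between powers of $Z_1$.
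\end{proof}

Let $\Lambda$ be an even unimodular lattice. We write elements of $U\oplus\Lambda$ as triples, with $(j,x,s)^2=x^2-2js$. For a primitive $w\in\Lambda$ with $w^2=2ab$, the map $(j,x,s)\mapsto x-jw/a$ identifies $(a,w,b)^\perp/(a,w,b)$ with the even unimodular lattice
\[
\Lambda_{w,a}=\big\{x-jw/a\ :\ x\in\Lambda,\ j\in\BZ,\ (x,w)\equiv bj\bmod a\big\}\subset\Lambda_\BQ.
\]

\begin{prop}\label{lattice}
Let $\Lambda=\widetilde H(S,\BZ)$. There is a Hodge isometry $\varphi:\widetilde H(S',\BZ)\to\Lambda_{w,a}$ such that $(G,dB,\varphi^{-1}\iota)$ is a frame.
\end{prop}

\begin{proof}
\emph{Step 1: the rational isometry.} By Lemma \ref{Z}, $Z_a^H$ is a polynomial in $Z_1^H$, and $e^{dB}Z_1^He^{-dB}$ commutes with $\so(w^\perp)$. So $\so(w^\perp)$ preserves the image of $e^{dB}G^H$. This map multiplies the Mukai pairing by $\binom{a+b}{a}$. We get an orthogonal action of $\so(w^\perp)$ on $\widetilde H(S',\BQ)$.

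By Mukai \cite{Mukai}, $\CE_a$ induces a Hodge isometry $\theta:H^2(S,\BZ)_{H,a}\to H^2(S',\BZ)$. Let $\lambda\in\Pic(S)\cap H^\perp$, and let $x_\lambda$ be a $K$-class with Mukai vector $(0,\lambda,0)$. The line bundles $\det R\Gamma(\CE_j\otimes x_\lambda)^{-1}$ agree on the correspondences, since $\chi(x_\lambda)=0$. On $S^{[d]}$ this line bundle descends from $\lambda^{\boxtimes d}$. On $S'$ it is $\theta(\lambda)$, for a suitable choice of the sign of $\theta$.

Tensoring with $\lambda$ is an automorphism $\tau$ of $W$, and $\tau^*e^BP^H=e^BP^He^\lambda$. So $\tau^*$ is the action of $e^\lambda\in\Gamma$, because the K\"unneth components of $e^B\ch(\CU)$ generate the cohomology \cite{MarGen}. The map $G^H$ is a multiple of $(\Phi F)^H(F^{(a-1)})^H$. By the definition of $\CQ_d$ we get $\tau^*e^{dB}G^H=e^{dB}G^He^{\theta(\lambda)}$. Thus multiplication by $\lambda$, as an element of $\so(w^\perp)$, acts on $\widetilde H(S',\BQ)$ as multiplication by $\theta(\lambda)$.

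In particular the representation is nontrivial. Having dimension $24$, it is the sum of the standard representation and a line. Choose an equivariant isomorphism $\varphi:\widetilde H(S',\BQ)\to\Lambda_\BQ$. It respects the Hodge structures, since the Weil operator lies in $\so(w^\perp)_\BC$. Let $f,f'$ be the point classes of $S,S'$. They span the images of $\lambda^2$ and $\theta(\lambda)^2$, so we can normalize $\varphi(f')=f$.

On the standard summand, $\varphi$ multiplies the form by some $c$. It therefore takes a vector of rank $1$ in this summand to a vector of rank $c$. Multiplying by $\theta(\lambda)$ gives $\varphi\theta(\lambda)\equiv c\lambda$ modulo $f$. Comparing squares gives $c=1$. The invariant line is algebraic and orthogonal to $f'$ and to all $\theta(\lambda)$, so modulo $f'$ it is spanned by $\theta(H)$. After rescaling on this line, $\varphi$ is an isometry, and
\begin{equation}\label{picard}
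\varphi\theta(x)\equiv x\bmod\BQ f,\qquad x\in\Pic(S)_\BQ.
\end{equation}

\emph{Step 2: $f'$ is in the image of $G^R$ on integral $K$-theory.} The correspondence between $S'$ and $M_0$ is a Grassmann bundle $\varpi$ over $S'$. Let $\CS$ be its tautological subbundle. The pullback of $\CE_0$ is the quotient of $\CE_a$ by $\CO_S\boxtimes\CS$, up to a line bundle. The pullback of $\CO_\BP(1)$ generates the relative Picard group, and $R\varpi_*\CS=0$. So for a suitable $l$ and all $x\in D^b(S)$, the functor $F^{(a)R}$ sends $R\Gamma(x\otimes\CE_0)\otimes\CO_\BP(l)$ to $R\Gamma(x\otimes\CE_a)$, up to a shift and a line bundle on $S'$. The claim follows, since $\CE_a$ is the kernel of an equivalence.

\emph{Step 3: the integral structure.} Choose $y\in\Lambda$ with $(y,w)=1$. Then $B$ is congruent modulo $H^2(W,\BZ)$ to the degree $2$ part of $e^BP^H(y)$. So $\gamma B-B$ is integral for all $\gamma\in\Gamma$. Since $\Gamma$ acts by monodromy, it preserves the lattice of Mukai vectors of $K_{\mathrm{top}}(W)$ multiplied by $e^{dB}$. Hence it preserves the sublattice $G^R(K_{\mathrm{top}}(W))$ of $\widetilde H(S',\BZ)$.

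By Step 2, the lattice $\Lambda''=\varphi(\widetilde H(S',\BZ))$ contains $\Gamma f$. This orbit spans $w^\perp\cap\Lambda$ by Eichler's criterion \cite[Proposition 3.3]{GHS}. In particular $\Lambda''$ splits off $H^0(S,\BZ)\oplus H^4(S,\BZ)$. By \eqref{picard}, it has the same algebraic part as $\Lambda_{w,a}$.

Finally, the discriminant group of $w^\perp\cap\Lambda$ is generated by the projection of a divisor of degree $1$. So an integral lattice containing $w^\perp\cap\Lambda$ is generated by $w^\perp\cap\Lambda$ and its algebraic part. Therefore $\Lambda''=\Lambda_{w,a}$.
\end{proof}

\section{Deformations and the proof of Theorem \ref{thmB}}\label{sec4}

\subsection{Semiregularity}

We use the following theorem \cite[Theorem 1.1 and Sections 3--4]{Perry}, which builds on \cite{BF,Pridham}. Consider a smooth projective family with a $\mu_r$-gerbe, and a twisted perfect complex on one fiber. Assume that the complex is semiregular, that it has no negative self-extensions, and that its Chern character remains of Hodge type. Then it extends over an \'etale neighborhood in the base. Here Chern characters are computed on the gerbe, which has the same rational Chow ring and cohomology as the underlying variety. Our fibers have $H^3(-,\BZ)=0$, so all Brauer classes are topologically trivial.

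\begin{lem}\label{semireg}
Let $P_1,P_2$ be frames from the same surface $S$ to $X_1,X_2$. Then $Q=P_2P_1^R$ has self-extensions only in nonnegative even degrees, and it is semiregular.
\end{lem}

\begin{proof}
By adjunction, $\Ext^*(Q,Q)=HH^*(S)\otimes H_{P_1}\otimes H_{P_2}$. This gives the first claim, and $\dim\Ext^2(Q,Q)=24$. The action of $HH^2(X_1\times X_2)$ on the class of $Q$ in Hochschild homology factors through the semiregularity map. So it suffices to show that this action is injective on the $24$-dimensional space $H^2(\CO_{X_1})\oplus HH^2(X_2)$. The group $HH^2(X_i)$ acts faithfully on cohomology, as the part of the LLV algebra of Hodge type $(-1,1)$; see \cite{Taelman}. This part is stable under conjugation by $e^{B_i}$. We may therefore replace $P_i^H$ by $e^{B_i}P^H_i$. Its image $I_i$ is a copy of $H^2(X_i)\oplus\BQ$ on which the Mukai pairing is nondegenerate.

We claim that no nonzero element of type $(-1,1)$ annihilates $I_i$. The annihilator is a subalgebra which is normalized by $\so(H^2)$ and does not contain it. If the claim fails, the annihilator contains $x\wedge H^2$ for some nonzero $x\in U_\BC$. Taking brackets shows that $x$ is isotropic. So $I_i$ is killed by all Lefschetz operators, or by all dual Lefschetz operators. By hard Lefschetz, $I_i$ then lies on one side of the middle degree, and its middle components are LLV invariant. The pairing on $I_i$ factors through these components, which contradicts nondegeneracy.

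Now suppose that $\xi\circ Q^H+Q^H\circ\bar\sigma=0$, with $\xi\in HH^2(X_2)$ and $\bar\sigma\in H^2(\CO_{X_1})$. Then $\bar\sigma$ preserves $\ker Q^H=I_1^\perp$, and hence $I_1$. If $\bar\sigma\neq0$, then by equivariance all of $H^2(X_1)$ preserves $I_1$. This gives an equivariant map $H^2(X_1)\to\so(I_1)$ with nilpotent values. An equivariant map is a multiple of the wedge product with the invariant vector, which is not isotropic. So the map is zero, contradicting the claim. Thus $\bar\sigma=0$. Then $\xi$ annihilates $I_2$, so $\xi=0$.
\end{proof}

\subsection{Deforming the complexes}\label{setup}

Keep the notation of Proposition \ref{lattice}. Consider four frames
\[
P_1,P_2\ \text{ from }S,\qquad P_3,P_4\ \text{ from }S',
\]
with targets $X_1,\dots,X_4$. We take $X_2=X_4=W$, $P_2=P$, and $P_4=G$. We assume that $P_1$ and $P_3$ are the frames of Section \ref{frames} for good polarized surfaces of genus $n$, precomposed with derived equivalences. Through $\iota$ and $\varphi$, every $H^2(X_i,\BQ)$ is a hyperplane of $\Lambda_\BQ$.

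Let $T_0$ be a nondegenerate lattice contained in all these hyperplanes, such that $T_0\otimes\BC$ contains the period. A deformation of $(X_1,X_2,X_3)$ is \emph{coupled} if the three periods remain equal and remain in $T_0\otimes\BC$.

\begin{prop}\label{deform}
Let $(Y_1,Y_2,Y_3)$ be obtained from $(X_1,X_2,X_3)$ by finitely many coupled deformations in algebraic families of projective varieties, passing each time to a sufficiently close fiber. Then there is an isomorphism $h(Y_1)\simeq h(Y_3)$ which induces an isomorphism of cohomology rings.
\end{prop}

\begin{proof}
Let $2n_i=\dim X_i$. For $i\leq3$, consider the gerbe of $(2n_i-2)$-th roots of the line bundle $\CN$ on $X_i$. It extends over an \'etale neighborhood in the base. We twist the kernel of $P_i$ by the tautological root, and that of $P_4$ by its $d$-th power. This multiplies the Chern characters by $e^{B_i}$. We may work over the completed local ring of the base, by Grothendieck existence and Artin approximation. All conditions used in Steps 1--3 are open, so these steps can be repeated for the next deformation.

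\emph{Step 1: the kernels.} For $i,j\in\{1,2\}$ or $i,j\in\{3,4\}$, put $\CF^{ij}=P_jP_i^R[-2]$. Its Chern character is invariant under the diagonal action of $\so(T_0)$, whose complexification contains the Weil operators of the nearby fibers. So it remains of Hodge type, and $\CF^{ij}$ deforms by Lemma \ref{semireg}. A complex with $\Ext^1=0$ has at most one deformation. Hence the isomorphisms describing the convolutions and the adjoints of the $\CF^{ij}$ deform too. On nearby fibers we get
\begin{equation}\label{units}
[\CF^{jk}]\circ[\CF^{ij}]=\dim(H_{P_j})\,[\CF^{ik}],\qquad[\CF^{ij}]^\dagger=[\CF^{ji}].
\end{equation}

The complex $Z_1=\Sym^d(\CF^{22})[2d]$ deforms with $\CF^{22}$. If $Z_i$ deforms, then so does $Z_1Z_i$. Its idempotents lift, as it has $\Ext^1=0$ by Lemma \ref{Z}. So $Z_{i+1}$ deforms. By uniqueness, the decompositions of Lemma \ref{Z} and the isomorphism $Z_a\simeq\CF^{44}[2]$ persist. Therefore $\prod_{i=0}^a([Z_1]-c_i)=0$, and
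\begin{equation}\label{top}
[\CF^{44}]=\frac1{a!^2}\prod_{i=0}^{a-1}([Z_1]-c_i)=\binom{a+b}{a}\pi,
\end{equation}
where $\pi$ is the projector onto the $c_a$-eigenspace of $[Z_1]$.

\emph{Step 2: the diagonal.} Fix $i\leq3$, and write $X=X_i$, $g=n_i$, $\CF=\CF^{ii}$. We show that $K=\ch(\CF)$ is admissible on nearby fibers. Condition (a) of Definition \ref{adm} follows from \eqref{units} and from the cohomology of the original fiber, where $K$ is $\so(H^2)$-invariant and $\iota$ is Mukai's isometry.

On the original fiber, $\CF$ has amplitude $[0,2]$, and the counit $\CF\to\CO_\Delta[-2]$ is an isomorphism on second cohomology sheaves. The counit extends to the family, since $\Ext^1(\CF,\CO_\Delta[-2])=\Ext^1(P_i,P_i)=0$. It remains an isomorphism on second cohomology sheaves, because $\CO_\Delta$ is flat over the base. Also $\CF^\vee$ is the transpose of $\CF[2]$. So away from the diagonal, $\CF[1]$ is a twisted vector bundle of rank $2g-2$. Hence $c_{2g}(-K)$ is a multiple of $[\Delta]$. On the original fiber the multiple is $1$. Indeed, Markman's formula \cite{MarGen} holds for every twist of $\CU$ by a line bundle, and so, by polynomiality, for rational twists.

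\emph{Step 3: the relation.} With the factors labeled as in \eqref{cycle}, consider the equivariant complex
\[
\CR=R\pr_*\Big(\bigotimes_{j=1}^{2g-1}\CF_{j0}\otimes\CF_{0\infty}\Big)
\]
on $X^{2g-1}\times X$. It is defined in the family, as the twist on the factor $0$ is trivial. Transform Proposition \ref{basepoint}(a) by $\CU^\vee$ on the first $2g-1$ factors and by $\CU$ on the last. On the original fiber we get
\begin{equation}\label{Rind}
\CR\simeq\Ind(\CA'\boxtimes\CF),
\end{equation}
where $\CA'$ on $X^{2g-2}$ is the transform of $\CA[-g-1]$.

The obstruction to deforming $\CA'$ together with \eqref{Rind} lies in $H^1$ of the cone of
\[
\RHom(\CA',\CA')^{\FS_{2g-2}}\to\RHom(\CR,\CR)^{\FS_{2g-1}}.
\]
We check that this cone lies in degrees $\geq2$. Transforming one factor tensors $\RHom$ with $H_{P_i}$. Since $\CA$ is a sheaf, $\RHom(\CA',\CA')$ lies in degrees $\geq0$. The endomorphisms of one summand of \eqref{Rind} are $\RHom(\CA',\CA')\otimes\RHom(\CF,\CF)$, and $\RHom(\CF,\CF)$ is $\BC$ plus terms of degree $\geq2$. Two different summands of $\Ind(\CA\boxtimes\CO_\Delta)$ are supported on transverse diagonals, so $\RHom$ between them is $\RHom(\CA,\CA)[-2]$. This proves the assertion, and \eqref{Rind} deforms.

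Take a permutation of cycle type $m$. Restrict \eqref{Rind} to its fixed locus, and take the Chern character of its trace. The trace of a cycle on $\CF^{\otimes m_j}$ has Chern character $\psi^{m_j}K$. On the right-hand side only the fixed points of the permutation contribute. We obtain \eqref{cycle}, where the $D_m$ are the Chern characters of the traces on $\CA'$. The cohomological identity in Definition \ref{adm}(c) is locally constant, and it holds on the original fiber by Proposition \ref{basepoint}(b). So $K$ is admissible.

\emph{Step 4: conclusion.} By Proposition \ref{present}, the class $\ch(\CF^{22})$ on $Y_2$ has a presentation $p_2:V\to h(Y_2)$. Let $p_4:V\to h(Y_2)$ be given by Proposition \ref{second}. By \eqref{top} we have $p_4p_4^\dagger=[\CF^{44}]$. By \eqref{units}, the morphisms
\[
p_1=\frac1{n_2}[\CF^{21}]\,p_2,\qquad p_3=\binom{a+b}{a}^{-1}[\CF^{43}]\,p_4
\]
are presentations of $\ch(\CF^{11})$ and $\ch(\CF^{33})$ by the same Mukai motive $V$. We conclude by Theorem \ref{structure}.
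\end{proof}

\subsection{Mukai lattices}

For $X$ of $K3^{[n]}$-type, Markman defines an even unimodular lattice $\Lambda$ of signature $(4,20)$ with a Hodge structure, and a primitive algebraic vector $v$ with $v^2=2n-2$ and $v^\perp=H^2(X,\BZ)$. The pair $(\Lambda,v)$ is compatible with parallel transport, it is the usual pair for moduli spaces of sheaves, and it determines $X$ up to birational equivalence \cite[Section 9]{MarSur}. The algebraic part $\Lambda^\alg$ contains a positive plane.

\begin{lem}\label{neighbor}
Let $X,X'$ be as in Theorem \ref{thmB}, with pairs $(\Lambda,v)$ and $(\Lambda',v')$. There are integers $1\leq a<b$ and a primitive $w\in\Lambda^\alg$ with $w^2=2ab$ such that $\Lambda'$ is Hodge isometric to $\Lambda_{w,a}$.
\end{lem}

\begin{proof}
Choose $\beta\in\Lambda'_\BQ$ with $T(X)=\{y\in T(X'):(\beta,y)\in\BZ\}$. Then $y\mapsto(0,y,(\beta,y))$ is a primitive embedding of $T(X)$ in $U\oplus\Lambda'$. By \cite[Theorem 1.14.4]{Nik}, an isometry $U\oplus\Lambda'\simeq U\oplus\Lambda$ carries it to the given embedding of $T(X)$. The image of $(0,0,1)$ is a primitive isotropic vector $k=(a,w,b)\in U\oplus\Lambda^\alg$ with $k^\perp/k\simeq\Lambda'$.

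We may change $k$ by a sign, by swapping $a$ and $b$, and by the transvections
\[
(a,w,b)\mapsto\big(a,\ w+ax,\ b+(w,x)+ax^2/2\big),\qquad x\in\Lambda^\alg.
\]
So we can assume $b\neq0$. Let $c$ be the largest integer dividing both $w$ and $b$. Since $\Lambda^\alg$ has rank at least $2$, the coset $w+b\Lambda^\alg$ contains $c$ times a primitive vector of arbitrarily large positive square. Replace $w$ by such a vector, keeping $b$ fixed. Then $a\neq0$, and no prime divides both $a$ and $w$, because $k$ is primitive. Make $a>0$, and repeat this step with $w+a\Lambda^\alg$, keeping $a$ fixed. Now $w$ is primitive and $b$ is as large as we like.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Identify $\Lambda'$ with $\Lambda_{w,a}$ by Lemma \ref{neighbor}, and put $g=ab+1$. Let $N_0\subset\Lambda^\alg_\BQ$ be spanned by $v,v',w$ and one ample class on each of $X$ and $X'$. It contains a positive plane, so it is nondegenerate. The lattice $T_0=N_0^\perp\cap\Lambda$ has signature $(2,l)$ with $l\geq17$, and its discriminant group has at most $5$ generators. So it contains $U^{\oplus2}$ by \cite[Corollary 1.13.5]{Nik}. Each point of the period domain $\mathcal D$ of $T_0$ defines Hodge structures on $\Lambda$ and $\Lambda'$. The group $\widetilde O(T_0)$ of isometries of $\Lambda$ fixing $N_0$ preserves $\Lambda'$, and the quotient $\mathcal D/\widetilde O(T_0)$ is irreducible.

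\emph{Step 1: a special point.} Consider the $K3$ surfaces polarized by the lattice
\[
\begin{pmatrix}2g-2&r\\r&2n-2\end{pmatrix},\qquad r\text{ a large prime}.
\]
On a very general such surface, each basis vector becomes ample after a sign change and reflections. As $r$ varies, we get infinitely many divisors in the moduli spaces of genus $g$ and of genus $n$. Surfaces of Picard rank $20$ are dense in each divisor. So there is a surface $S$ of Picard rank $20$ with good polarizations $H$ of genus $g$ and $H_1$ of genus $n$.

Embed $T(S)$ primitively in $U^{\oplus2}\subset T_0$. This defines a point of $\mathcal D$, at which $\Lambda$ and $\Lambda'$ are both Hodge isometric to $\widetilde H(S,\BZ)$ by \cite{Nik}. The complements of $U^{\oplus2}$ in $\Lambda$ and $\Lambda'$ are algebraic and unimodular of signature $(2,18)$. So $v,w,v'$ have divisibility $1$ in the respective algebraic lattices, as do $(0,H,0)$ and $(0,H_1,0)$. By Eichler's criterion, we can identify $\Lambda=\widetilde H(S,\BZ)$ so that $w=(0,H,0)$. Proposition \ref{lattice} then identifies $\Lambda'=\widetilde H(S',\BZ)$.

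Likewise there are Hodge isometries $\Lambda\to\widetilde H(S,\BZ)$ and $\Lambda'\to\widetilde H(S,\BZ)$ sending $v$ and $v'$ to $(0,H_1,0)$. Composing with $-1$ on $H^0\oplus H^4$ if necessary, we may assume that they preserve the orientation of the positive directions. They are then induced by derived equivalences \cite[Corollary 10.13]{HuyFM}. Composing these with the frame of $(S,H_1)$ gives $P_1$ and $P_3$. We are now in the situation of Section \ref{setup}, and $X_1,X_2,X_3$ have the pairs $(\Lambda,v)$, $(\Lambda,w)$, $(\Lambda',v')$.

\emph{Step 2: general points.} The varieties $X_i$ need not have ample classes in $N_0$, so we deform twice. Recall that the ample cone is a chamber cut out by the algebraic members of a set of wall classes. This set is invariant under parallel transport and has bounded squares \cite{BHT}.

For $i\leq3$ choose an ample class $A_i$ on $X_i$, and let $L_i$ be its orthogonal projection to $N_0$. Then $L_i$ lies in the positive cone of $X_i$. As $A_i$ varies in a small open set, the segment $[A_i,L_i]$ meets only finitely many walls. None of their classes lies in $N_0$, because the pairing with a class in $N_0$ is constant along the segment. Since $\dim\Lambda^\alg_\BQ/N_0\geq17$, for general $A_i$ none of them lies in
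\[
N_1=N_0+\BQ A_1+\BQ A_2+\BQ A_3
\]
either.

First deform the triple with periods in $N_1^\perp$, polarized by the $A_i$. On a very general nearby fiber, all algebraic classes lie in $N_1$, so the $L_i$ are ample. Then deform with periods in $\mathcal D$, polarized by the $L_i$. Both deformations exist as algebraic families, obtained from moduli spaces of polarized varieties with level structure. By Proposition \ref{deform}, the theorem holds for pairs $(Y_1,Y_3)$ whose periods fill a nonempty open subset of $\mathcal D$.

\emph{Step 3: specialization.} The space $N_0$ contains ample classes of $X$ and $X'$. So $(X,X')$ is a fiber of a projective family of pairs over an irreducible nonsingular base, with a dominant period map to $\mathcal D/\widetilde O(T_0)$. Over a nonempty analytic open subset of the base, the two fibers are birational to some $Y_1$ and $Y_3$ from Step 2. By Rie\ss\ \cite{Riess}, birational hyper-K\"ahler varieties have isomorphic Chow motives, compatibly with the cup-product. So the theorem holds over this open subset.

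The isomorphisms, their inverses, and the rational equivalences between their compositions and the diagonals are parametrized by countably many varieties over the base. One of these varieties dominates the base. Hence the required correspondences exist on the geometric generic fiber. Specialization respects compositions and cohomology classes, so they exist for $(X,X')$. This proves Theorem \ref{thmB}, and with it Theorem \ref{thmA}. \qed

\end{document}
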